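\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\SL}{SL}

\title{Beck's discrepancy theorem on curves and fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
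\maketitle

\begin{abstract}
We prove that Beck's zero--one law for the discrepancy of Kronecker sequences holds on every non-degenerate planar curve. This determines the almost sure maximal order of the discrepancy of $(nx,nx^2)$. On an arbitrary non-degenerate manifold in $\RR^d$ we obtain Beck's upper bound with one additional factor $\log\log N$. We also determine exactly which fibres $\{\alpha\}\times\RR^m$ with $m\ge2$ obey Beck's law.
\end{abstract}

\section{Introduction}

The multiples of a point $\gamma\in\RR^d$, taken modulo one, form its \emph{Kronecker sequence}. The basic quantitative problem about this sequence is to decide how evenly its first $N$ terms are spread. This is measured by the \emph{discrepancy}
\[
\Delta(\gamma;N)=\sup_B\big|\#\{1\le n\le N:\{n\gamma\}\in B\}-N\lambda(B)\big|,
\]
where $B$ runs over the boxes $\prod[a_i,b_i)\subseteq[0,1)^d$ and $\lambda$ is Lebesgue measure.

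\subsection{Basic metric properties of discrepancy}

We write $\log x$ for $\max\{1,\ln x\}$. Throughout, $\varphi:(0,\infty)\to(0,\infty)$ is non-decreasing and
\[
\Phi(N)=(\log N)^d\,\varphi(\log\log N).
\]
Khintchine \cite{Kh} found the almost sure size of $\Delta$ for $d=1$. In higher dimensions Schmidt \cite{Sch} obtained the bound $(\log N)^{d+1+\varepsilon}$, and thirty years later Beck \cite{Beck} gave the complete answer.

\begin{theorem}[Beck, 1994]\label{Beck}
For almost every $\gamma\in\RR^d$,
\begin{equation}\label{law}
\limsup_{N\to\infty}\frac{\Delta(\gamma;N)}{\Phi(N)}
\begin{cases}
<\infty&\text{if }\ \sum_j1/\varphi(j)<\infty,\\[1ex]
=\infty&\text{if }\ \sum_j1/\varphi(j)=\infty.
\end{cases}
\end{equation}
\end{theorem}

Theorem \ref{Beck} gives no information when the coordinates of $\gamma$ depend on each other, as for $\gamma=(x,x^2)$. We call a submanifold $\cM\subseteq\RR^d$ \emph{of Beck type} if, for every $\varphi$, almost every $\gamma\in\cM$ satisfies \eqref{law}. We would like to know which manifolds have this property.

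\subsection{Background and our results}

A manifold is \emph{non-degenerate} if, at almost every point, the partial derivatives of a local parametrisation up to some order span $\RR^d$. For a planar curve this means that the curvature is non-zero almost everywhere. Several theorems of metric Diophantine approximation have been carried over to manifolds.
\begin{itemize}
\item \emph{Non-degenerate manifolds.} Kleinbock and Margulis \cite{KM} proved that they are strongly extremal. Bernik, Kleinbock and Margulis \cite{BKM} established the convergence theory for linear forms.
\item \emph{Planar curves.} Khintchine's theorem holds by \cite{BDV,VV}. The divergence half of Gallagher's theorem was recently proved by Datta and Jana \cite{DJ}, following work of Chow and Yang \cite{CY} on lines.
\item \emph{Fibres.} Versions of Gallagher's theorem with a fixed coordinate are given in \cite{BHV,Chow}.
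\end{itemize}
As far as we know, no manifold of positive codimension has been shown to be of Beck type. Our main result settles the problem for non-degenerate curves in the plane.

\begin{theorem}\label{curves}
Every non-degenerate $C^3$ curve in $\RR^2$ is of Beck type.
\end{theorem}

For example, for almost every $x$ the discrepancy of $(nx,nx^2)$ is $O((\log N)^2(\log\log N)^{1+\varepsilon})$, and it exceeds $(\log N)^2\log\log N$ infinitely often. In arbitrary dimension we reach Beck's power of $\log N$ but lose a factor $\log\log N$.

\begin{theorem}\label{manifolds}
Let $\cM\subseteq\RR^d$ be non-degenerate and suppose that $\sum_j1/\varphi(j)<\infty$. Then $\Delta(\gamma;N)\ll\Phi(N)\log\log N$ for almost every $\gamma\in\cM$.
\end{theorem}

Thus the discrepancy of $(nx,nx^2,\dots,nx^d)$ is $O((\log N)^d(\log\log N)^{2+\varepsilon})$ for almost every $x$. For fibres we have a necessary and sufficient condition.

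\begin{theorem}\label{fibres}
Let $\ell\ge1$, $m\ge2$, $d=\ell+m$ and $\alpha\in\RR^\ell$. The fibre $\{\alpha\}\times\RR^m$ is of Beck type if and only if
\begin{equation}\label{criterion}
\Delta(\alpha;N)\ll(\log N)^d\log\log N.
\end{equation}
\end{theorem}

When $\ell=1$, condition \eqref{criterion} holds for badly approximable $\alpha$ and fails for Liouville numbers. Combining the last two theorems with Fubini's theorem gives the following.

\begin{corollary}
If $\cM\subseteq\RR^\ell$ is non-degenerate and $m\ge2$, then $\cM\times\RR^m$ is of Beck type.
\end{corollary}

\begin{remark}
Theorem \ref{curves} uses an equidistribution theorem from the preprint \cite{DJ}, stated below as Theorem \ref{DJ}, which is based on Yang's effective version of Ratner's theorem \cite{Yang}. The other results do not depend on it.
\end{remark}

Let $\norm{\cdot}$ denote the distance to the nearest integer and $|\cdot|$ the maximum norm. For $h\in\ZZ^d\setminus\{0\}$ put
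\[
r(h)=\prod_{i=1}^d\max\{1,|h_i|\},\qquad Y_h(\gamma)=\frac1{r(h)\norm{h\cdot\gamma}}.
\]
The Erd\H os--Tur\'an--Koksma inequality bounds $\Delta(\gamma;N)$ by $\sum_{|h|\le N}Y_h$. This sum is $\gg(\log N)^{d+1}$ for every $\gamma$ (see \cite[\S1]{BHV}), so it cannot give the exponent $d$. Beck discovered that the small terms cancel, and he proved this in part by averaging over $\gamma\in\RR^d$. We discard them by a deterministic argument, Proposition \ref{main}. The closest earlier results of this kind are Skriganov's bounds for lattice points in polyhedra \cite{Skr} and the bound of Chow and Technau for smooth discrepancy \cite{CT}. The remaining terms have heavy tails and need second moment estimates. On curves we carry these out in the space of lattices, which Dolgopyat and Fayad \cite{DF} used to study the same small divisors for Lebesgue measure.

\section{Preliminary results}

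\subsection{Discrepancy and small divisors}

We write $e(x)=e^{2\pi ix}$. A single large $Y_h$ forces a large discrepancy.

\begin{lemma}\label{lower}
If $Y_h(\gamma)\ge y\ge16$ and $N=\lfloor r(h)y/8\rfloor$, then $\Delta(\gamma;N)\gg_d y$.
\end{lemma}

\begin{proof}
We have $N\norm{h\cdot\gamma}\le1/8$, so $\sum_{n\le N}\cos(2\pi nh\cdot\gamma)\ge N/2\gg r(h)y$. By the Koksma--Hlawka inequality \cite[Chapter 2, \S5]{KN}, the same sum is $\ll_d r(h)\Delta(\gamma;N)$.
\end{proof}

Next comes a version of the classical transference argument. For $t\in\ZZ_{\ge0}^d$ let $\sigma(t)=t_1+\dots+t_d$.

\begin{lemma}\label{transference}
Suppose that an integer $1\le n\le2^{\sigma(t)}/K$, where $K\ge1$, satisfies $\norm{n\gamma_i}\le2^{-t_i}$ for all $i$. Then $Y_h(\gamma)\ge K^{1/d}/d$ for some $h\ne0$ with $r(h)\le n$.
\end{lemma}

\begin{proof}
By continuity there is $\rho\in[2^{-|t|},1]$ with $\prod_i\max\{1,\rho2^{t_i}\}=n$, and then $\rho\le K^{-1/d}$. Some $\rho2^{t_i}$ is at least $1$, so more than $n$ integer vectors satisfy $0\le h_i\le\rho2^{t_i}$. Let $p$ be an integer vector nearest to $n\gamma$. By the pigeonhole principle there is $h\neq0$ with $|h_i|\le\rho2^{t_i}$ and $n\mid h\cdot p$. Then $r(h)\le n$ and $\norm{h\cdot\gamma}\le|h\cdot(n\gamma-p)|/n\le d\rho/n$.
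\end{proof}

We call $\gamma$ \emph{log-bad} if $Y_h(\gamma)\ll(\log r(h))^{d+1}$ for all $h\ne0$. The same exponent $d+1$ is used for points $\alpha\in\RR^\ell$ with $\ell<d$.

Fix $0\le\ell<d$. Write $\gamma=(\alpha,\beta)$ and $h=(h',h'')$, where $\alpha$ and $h'$ have $\ell$ coordinates. If $\ell=0$, we set $\Delta(\alpha;N)=0$. From now on
\[
T=2^j,\qquad \kappa=d(d+1)+1,
\]
and we define
\[
\cZ_j=\{h:\ 2^{T/2}<|h|\le2^T,\ h''\ne0\},\qquad
S_j(\gamma)=\sum_{h\in\cZ_j}Y_h(\gamma)\,\one\{Y_h(\gamma)\ge T^{-\kappa}\}.
\]

\begin{proposition}\label{main}
Let $\gamma$ be log-bad, and let $J\ge1$ be least with $2^J\ge3\log_2N$. Then
\[
\Delta(\gamma;N)\le\Delta(\alpha;N)+O_\gamma\Big(2^{dJ}+\sum_{j\le J}S_j(\gamma)\Big).
\]
\end{proposition}

\begin{proof}
Put $H=2^J$. Let $B=\prod I_i$ be a box and let $u_i$ be the indicator function of $I_i$ on $\RR/\ZZ$. Fix an even smooth $\chi:\RR\to[0,1]$ which equals $1$ on $[-1,1]$ and vanishes outside $(-2,2)$. For integers $t\ge0$ let
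\[
P_tu_i(x)=\sum_{h\in\ZZ}\chi(2^{1-t}h)\,\hat u_i(h)\,e(hx).
\]
This is the convolution of $u_i$ with a dilate of a fixed Schwartz function of integral one. Hence
\begin{equation}\label{decay}
|u_i(x)-P_tu_i(x)|\ll(1+2^t\dist(x,\partial I_i))^{-2}.
\end{equation}
As $\gamma$ is log-bad, the points $n\gamma_i$ with $1\le n\le N$ are $\gg N^{-3}\ge2^{-H}$ apart modulo one. By \eqref{decay}, replacing any of the $u_i$ by $P_Hu_i$ changes $\sum_{n\le N}\prod_iu_i(n\gamma_i)$ by $O(1)$.

Set $u_{i,0}=P_0u_i=\lambda(I_i)$ and $u_{i,t}=P_tu_i-P_{t-1}u_i$ for $t\ge1$. Then
\[
\prod_iP_Hu_i(x_i)=\sum_{t\in\{0,\dots,H\}^d}U_t(x),\qquad U_t(x)=\prod_iu_{i,t_i}(x_i).
\]
The terms with $t''=0$ add up to $\prod_{i>\ell}\lambda(I_i)\prod_{i\le\ell}P_Hu_i(x_i)$. Their sum over $x=n\gamma$, $1\le n\le N$, differs from $N\lambda(B)$ by at most $\Delta(\alpha;N)+O(1)$.

Now fix $t$ with $t''\ne0$. We have $|\hat U_t(h)|\le1/r(h)$. The frequencies $h$ of $U_t$ satisfy $h_i=0$ if $t_i=0$, and $2^{t_i-2}<|h_i|<2^{t_i}$ otherwise. In particular $h''\ne0$ and $r(h)\le2^{\sigma(t)}$. Let
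\[
K=C(1+|t|)^{d(d+1)},\qquad\theta=\min\{1/4,\ K2^{-\sigma(t)}\}.
\]
We choose $C=C(\gamma)$ so large that, by Lemma \ref{transference}, no $1\le n\le2^{\sigma(t)}/K$ satisfies $\norm{n\gamma_i}\le2^{-t_i}$ for all $i$. Let $v$ be the indicator function of $[\frac12,N+\frac12]$, and define the Schwartz function $V$ by $\hat V(\xi)=\chi(\xi/\theta)\hat v(\xi)$. We split
\[
\sum_{n=1}^NU_t(n\gamma)=\sum_{n\in\ZZ}(v-V)(n)U_t(n\gamma)+\sum_{n\in\ZZ}V(n)U_t(n\gamma).
\]

For the first sum, partition $\RR\times(\RR/\ZZ)^d$ into boxes with sides $1/\theta,2^{-t_1},\dots,2^{-t_d}$. By the choice of $K$, each box contains at most four points $(n,n\gamma)$. By \eqref{decay} and its analogue for $v$,
\[
|(v-V)(y)U_t(x)|\ll\big(1+\theta\dist(y,\{\tfrac12,N+\tfrac12\})\big)^{-2}\prod_i\big(1+2^{t_i}\dist(x_i,\partial I_i)\big)^{-2}.
\]
Summing over the boxes shows that the first sum is $O(1)$.

By Poisson summation the second sum equals $\sum_h\hat U_t(h)\sum_{k\in\ZZ}\hat V(k-h\cdot\gamma)$. Here $|\hat V(\xi)|\le1/|\xi|$, and $\hat V(\xi)=0$ for $|\xi|\ge2\theta$. So it is at most the sum of $Y_h$ over those frequencies of $U_t$ with $\norm{h\cdot\gamma}<2\theta$, and all of these have $Y_h>1/(2K)$. If such an $h$ lies in $\cZ_j$, then $j\le J$ and $|t|<T+2$. Hence $1/(2K)\ge T^{-\kappa}$ once $j$ is large in terms of $\gamma$, and the finitely many other $h$ contribute $O_\gamma(1)$. Each $h$ occurs for at most $2^d$ values of $t$, and there are $O(2^{dJ})$ values of $t$ in all. The result follows.
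\end{proof}

This reduces the two halves of \eqref{law} to statements about the $Y_h$. Given a family of points $\gamma$ carrying a measure, consider the following conditions.
\begin{itemize}
\item[\textbf{(C)}] Whenever $\psi:\NN\to(0,\infty)$ is non-decreasing with $\psi(j)\le j^2$ and $\sum1/\psi(j)<\infty$, almost every $\gamma$ is log-bad and satisfies $S_j(\gamma)\ll_\gamma T^d\psi(j)$.
\item[\textbf{(D)}] Whenever $\cJ\subseteq\NN$, $1\ll\psi(j)\ll j^2$ on $\cJ$ and $\sum_{j\in\cJ}1/\psi(j)=\infty$, almost every $\gamma$ admits infinitely many $j\in\cJ$ such that $Y_h(\gamma)\ge T^d\psi(j)$ for some $0<|h|\le2^T$.
\end{itemize}
A function $\psi$ as in \textbf{(C)} satisfies $\psi(j)\gg j$, by monotonicity.

\begin{lemma}\label{reduction}
If \textbf{(C)} holds and $\sum1/\varphi(j)<\infty$, then $\Delta(\gamma;N)\le\Delta(\alpha;N)+O_\gamma(\Phi(N))$ almost everywhere. If \textbf{(D)} holds and $\sum1/\varphi(j)=\infty$, then $\Delta(\gamma;N)/\Phi(N)$ is unbounded almost everywhere.
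\end{lemma}

\begin{proof}
For the first claim take $\psi(j)=\min\{\varphi(j/2),j^2\}$. The error term in Proposition \ref{main} is $O(2^{dJ}\psi(J))$, where $2^J\ll\log N$, and $J\le2\log\log N$ for large $N$.

For the second claim take $\cJ=\{j:\varphi(j)\le j^2\}$ and $\psi=R\varphi$ with $R\in\NN$. For each large $j$ supplied by \textbf{(D)}, Lemma \ref{lower} gives $N\le2^{(d+1)T}$ with $\Delta(\gamma;N)\gg_dRT^d\varphi(j)\gg_dR\,\Phi(N)$. These $N$ tend to infinity, and $R$ is arbitrary.
\end{proof}

\subsection{First moment estimates}

We need the following form of \cite[Theorems 1.3 and 1.4]{BKM}.

\begin{theorem}[Bernik--Kleinbock--Margulis]\label{BKM}
Let $x\mapsto\gamma(x)\in\RR^d$ be non-degenerate at $x_0$. There are a ball $B_0$ about $x_0$ and constants $C_0,\eta_0>0$ with the following properties.
\begin{itemize}
\item[(i)] If $|h|\ge C_0$ and $\delta>0$, the set of $x\in B_0$ with $\norm{h\cdot\gamma(x)}<\delta$ and $|\nabla(h\cdot\gamma)(x)|\ge C_0|h|^{1/2}$ has measure $O(\delta)$.
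\item[(ii)] Let $0<\delta\le1$, $K>0$, $H_i\ge1$ and $P=\delta KH_1\cdots H_d/\max H_i\le1$. The set of $x\in B_0$ for which some $h\ne0$ with all $|h_i|<H_i$ satisfies $\norm{h\cdot\gamma(x)}<\delta$ and $|\nabla(h\cdot\gamma)(x)|<K$ has measure $O(\max\{\delta,P\}^{\eta_0})$.
\end{itemize}
\end{theorem}

We treat two settings together.
\begin{itemize}
\item On a \emph{manifold} we take $\ell=0$ and $\gamma=\gamma(x)$ with $x\in B_0$. We put $Y_h^\sharp=Y_h$ where $|\nabla(h\cdot\gamma)|\ge C_0|h|^{1/2}$, and $Y_h^\sharp=0$ elsewhere.
\item On a \emph{fibre} we fix a log-bad $\alpha$, let $\beta$ range over $[0,1)^{d-\ell}$, and put $Y^\sharp_h=Y_h$.
\end{itemize}
In both cases $\lambda\{Y_h^\sharp\ge y\}\ll1/(r(h)y)$ for $h\in\cZ_j$ and large $j$. On a manifold this is (i), and on a fibre it holds because $h\cdot\gamma$ is uniformly distributed modulo one. For $\cA\subseteq\cZ_j$ write $W(\cA)=\sum_{h\in\cA}1/r(h)$, so that $W(\cZ_j)\ll T^d$. Summing and integrating the tail bound gives
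\begin{align}
\lambda\Big\{\max_{h\in\cA}Y_h^\sharp\ge y\Big\}&\ll W(\cA)/y,\label{max}\\
\int\sum_{h\in\cA}Y_h^\sharp\,\one\{T^{-\kappa}\le Y_h^\sharp\le T^{d+1}\}&\ll j\,W(\cA).\label{mean}
\end{align}

\begin{lemma}\label{first}
Let $\psi$ be as in \textbf{(C)}. In either setting, the following hold almost everywhere.
\begin{itemize}
\item[(a)] The point $\gamma$ is log-bad. For large $j$, every non-zero term of $S_j$ satisfies $Y_h=Y_h^\sharp\le T^d\psi(j)$.
\item[(b)] Given non-empty sets $\cA_j\subseteq\cZ_j$, the terms with $h\in\cA_j$ contribute at most $j\,W(\cA_j)\psi(j)$ to $S_j$ for all large $j$.
\end{itemize}
\end{lemma}

\begin{proof}
On a manifold, suppose that $h\in\cZ_j$ has $Y_h\ge T^{-\kappa}$ and $Y_h^\sharp=0$. Choose powers of two with $H_i/2\le\max\{1,|h_i|\}<H_i$. Then $x$ lies in the set of Theorem \ref{BKM}(ii) with
\[
\delta=2^{d+1}T^\kappa/(H_1\cdots H_d),\qquad K=C_0(\max H_i)^{1/2}.
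\]
Here $\max\{\delta,P\}\ll T^\kappa2^{-T/4}$, and there are $O(T^d)$ choices of the $H_i$. By the Borel--Cantelli lemma this happens, almost surely, for only finitely many $j$.

In both settings, \eqref{max} with $y=T^d\psi(j)$ and the Borel--Cantelli lemma now give the second part of (a). In particular $Y_h\le T^{d+1}$ for all $h\in\cZ_j$ and large $j$. No $Y_h$ with $h''\neq0$ is infinite, since the same would be true for the multiples of $h$. Hence $\gamma$ is log-bad. Part (b) follows from (a), \eqref{mean}, Markov's inequality and the Borel--Cantelli lemma.
\end{proof}

\subsection{Results needed to prove Theorem \ref{curves}}

Let $X=\SL_3(\RR)/\SL_3(\ZZ)$ be the space of unimodular lattices, with invariant probability measure $\mu$. Let $w\ge0$ be a bounded Borel function on $\RR^3$ with compact support, and put $F(\Lambda)=\sum_{\xi\in\Lambda\setminus\{0\}}w(\xi)$. The formulae of Siegel \cite{Sie} and Rogers \cite{Rog} give
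\begin{equation}\label{Rogers}
\int F\,d\mu=\int w,\qquad\int\Big(F-\int w\Big)^2d\mu\ll\int w^2.
\end{equation}
Given a curve $\gamma(x)=(x,f(x))$, let
\[
\Lambda_x=\{(h_0+h_1x+h_2f(x),h_1,h_2):h_i\in\ZZ\},\qquad a_{s,t}=\operatorname{diag}(2^{s+t},2^{-s},2^{-t}).
\]
The $C^q$ norm of a function on $X$ is the sum of the supremum norms of its Lie derivatives of order at most $q$.

\begin{theorem}[Datta--Jana {\cite[Theorem 2]{DJ}}]\label{DJ}
Let $f$ be $C^3$ with $f''(x_0)\ne0$, and let $I$ be a compact interval in a sufficiently small neighbourhood of $x_0$. There are $q\in\NN$ and $\eta>0$ such that
\[
\int_{I'}\phi(a_{s,t}\Lambda_x)\,dx=\lambda(I')\int\phi\,d\mu+O\big(2^{-\eta t}\norm{\phi}_{C^q}\big),
\]
uniformly for $0<t\le s$, subintervals $I'\subseteq I$ and functions $\phi$ of finite $C^q$ norm.
\end{theorem}

In \cite{DJ} this is stated for the dual lattices, with the coordinates in the opposite order. Passing to the dual and applying a signed permutation preserves $\mu$ and changes $C^q$ norms by bounded factors, so the two forms are equivalent.

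Put $c=\min\{1,\eta/(q+1)\}$. We say that $g\in\SL_3(\RR)$ is \emph{$\varepsilon$-small} if all entries of $g-\mathrm{Id}$ have modulus at most $\varepsilon$.

\begin{corollary}\label{transfer}
Let $0<t\le s$, and let $E,E^+\subseteq X$ be Borel sets with $gE\subseteq E^+$ for all $2^{-ct}$-small $g$. Then, for every subinterval $I'\subseteq I$,
\begin{align*}
\lambda\{x\in I':a_{s,t}\Lambda_x\in E\}&\le\lambda(I')\mu(E^+)+O(2^{-ct}),\\
\lambda\{x\in I':a_{s,t}\Lambda_x\in E^+\}&\ge\lambda(I')\mu(E)-O(2^{-ct}).
\end{align*}
\end{corollary}

\begin{proof}
Let $\mathcal O$ be a symmetric open neighbourhood of the identity, of radius $\asymp2^{-ct}$, such that all elements of $\mathcal O^2$ are $2^{-ct}$-small. Convolve $\one_{\mathcal OE}$ with a smooth non-negative bump of integral one supported in $\mathcal O$. This gives $\phi$ with $\one_E\le\phi\le\one_{E^+}$ and $\norm{\phi}_{C^q}\ll2^{cqt}$. Now apply Theorem \ref{DJ}.
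\end{proof}

Our sets $E$ will be built from the following regions. For $\xi=(\xi_0,\xi_1,\xi_2)$ write $\Nm\xi=|\xi_0\xi_1\xi_2|$. For $L\ge5$ and $2^{-L}\le u<v\le2^L$ let
\begin{align*}
\Omega(L;u,v)&=\{\xi:\ 1\le|\xi_1|,|\xi_2|\le2^L,\ \ u\le\Nm\xi\le v\},\\
\Omega^+(L;u,v)&=\{\xi:\ \tfrac12\le|\xi_1|,|\xi_2|\le2^{L+1},\ \ \tfrac u2\le\Nm\xi\le2v\}.
\end{align*}
Every coordinate of a point of $\Omega$ has modulus between $2^{-3L}$ and $2^L$. A $2^{-5L}$-small $g$ therefore changes each coordinate by at most a tenth of its size, so that
\begin{equation}\label{stable}
g\xi\in\Omega^+\quad\text{and}\quad\Nm(g\xi)\le2\Nm\xi\qquad(\xi\in\Omega).
\end{equation}
Using $\Nm\xi$ in place of $|\xi_0|$ as a variable, we also find
\begin{equation}\label{volume}
\int_\Omega G(\Nm\xi)\,d\xi\asymp L^2\int_u^vG,\qquad\int_{\Omega^+}G(\Nm\xi)\,d\xi\asymp L^2\int_{u/2}^{2v}G
\end{equation}
for $G\ge0$.

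\section{Proof of Theorem \ref{curves}: Planar curves}

Near almost every point, the curve is a graph over each coordinate axis and has non-zero curvature. It suffices to treat a short arc $\gamma(x)=(x,f(x))$, $x\in I$, on which Theorems \ref{BKM} and \ref{DJ} apply for both orderings of the coordinates. The two parameter measures are comparable, and we may take $I$ to be a dyadic interval. Fix a power of two $c_1\le c/10$. By Lemma \ref{reduction} we have to verify \textbf{(C)} and \textbf{(D)} with $d=2$ and $\ell=0$. Throughout, $j$ is large.

\subsection{The convergence case}

Put $A=T^2\psi(j)$. By Lemma \ref{first}(a) and the symmetry between the coordinates, it is enough to show that the terms of $S_j$ with $|h_2|\le|h_1|$ almost surely add up to $O(A)$.

The $h\in\cZ_j$ with $|h_2|\le2^{T/j}$ have total weight $W\ll T^2/j$. By Lemma \ref{first}(b) they contribute $O(A)$. Every other $h$ under consideration lies in one of the strips
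\[
\cA_k=\{h\in\cZ_j:\ |h_2|\le|h_1|,\ \ 2^{-k-1}T<\log_2|h_2|\le2^{-k}T\},\qquad1\le2^k\le j.
\]
We have $W(\cA_k)\ll2^{-k}T^2$. Let $A_k=2^{-k/2}A$. By \eqref{max}, the set of $x$ for which $Y_h^\sharp>A_k$ for some $k$ and some $h\in\cA_k$ has measure $\ll\sum_k2^{-k/2}/\psi(j)\ll1/\psi(j)$. This is summable in $j$. We may therefore assume that every term coming from $\cA_k$ satisfies $T^{-\kappa}\le Y_h\le A_k$.

Cover the points $(\log_2|h_1|,\log_2|h_2|)$, $h\in\cA_k$, by the squares
\[
Q=[s,s+L)\times[t,t+L),\qquad L=c_12^{-k}T,\quad s,t\in L\ZZ,
\]
that contain at least one of them. There are $O(2^k)$ such squares. Each has $2^{-k-1}T\le t\le s$, and so $5L\le ct$. Since $L\gg T/j$, the number $2^L$ exceeds any fixed power of $T$.

Fix $Q$ and take $\Omega=\Omega(L;1/A_k,T^\kappa)$ together with the corresponding $\Omega^+$. Define
\[
F_Q(\Lambda)=\sum_{\xi\in\Lambda\cap\Omega}\frac1{\Nm\xi},\qquad F_Q^+(\Lambda)=\sum_{\xi\in\Lambda\cap\Omega^+}\frac1{\Nm\xi}.
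\]
A term $Y_h$ belonging to $Q$ gives a vector $\xi\in a_{s,t}\Lambda_x\cap\Omega$ with $\Nm\xi=1/Y_h$. So these terms add up to at most $F_Q(a_{s,t}\Lambda_x)$. By \eqref{Rogers} and \eqref{volume},
\[
M_Q:=\int F_Q^+\,d\mu\ll L^2j,\qquad\int(F_Q^+-M_Q)^2\,d\mu\ll L^2A_k.
\]
By \eqref{stable}, $F_Q^+(g\Lambda)\ge F_Q(\Lambda)/2$ for all $2^{-ct}$-small $g$. Corollary \ref{transfer} then gives, for $z>0$,
\begin{equation}\label{tail}
\lambda\{x\in I:F_Q(a_{s,t}\Lambda_x)>2M_Q+z\}\ll\mu\{F_Q^+>M_Q+z/2\}+2^{-ct}.
\end{equation}
Let
\[
Z_Q(x)=\min\big\{A,\ \max\{0,\,F_Q(a_{s,t}\Lambda_x)-2M_Q\}\big\}.
\]
Multiplying \eqref{tail} by $2z$ and integrating over $0<z<A$, we obtain
\[
\norm{Z_Q}_{L^2(I)}^2\ll L^2A_k+A^22^{-ct}\ll L^2A_k.
\]
Now sum over the squares of all the strips. The triangle inequality gives
\[
\Big\lVert\sum_QZ_Q\Big\rVert_{L^2(I)}\ll\sum_k2^k\cdot2^{-k}T\cdot2^{-k/4}A^{1/2}\ll TA^{1/2}.
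\]
Hence $\sum_QZ_Q<A$ outside a set of measure $O(T^2/A)=O(1/\psi(j))$. Outside this set no $Z_Q$ equals $A$, and so the strips contribute at most
\[
A+2\sum_QM_Q\ll A+\sum_k2^{-k}T^2j\ll A.
\]
Here we used $j\ll\psi(j)$. The Borel--Cantelli lemma completes the proof of \textbf{(C)}.

\subsection{The divergence case}

Let $\cJ$ and $\psi$ be as in \textbf{(D)}. For $j\in\cJ$ put
\[
y=T^2\psi(j),\qquad s=t=T/2,\qquad L=c_1T,\qquad\Omega=\Omega\Big(L;\frac1{8y},\frac1{4y}\Big).
\]
By \eqref{volume}, the volume $\omega$ of $\Omega$ is $\asymp1/\psi(j)\ll1$. By \eqref{Rogers} and the Cauchy--Schwarz inequality,
\[
\mu\{\Lambda:\Lambda\cap\Omega\ne\emptyset\}\gg\frac{\omega^2}{\omega^2+\omega}\gg\frac1{\psi(j)}.
\]
Let $\cB_j$ be the union of the dyadic intervals of length $2^{-4T}$ in $I$ that contain a point $x$ with $a_{s,t}\Lambda_x\cap\Omega^+\ne\emptyset$. By \eqref{stable} and Corollary \ref{transfer}, there is $c_2>0$, independent of $j$, such that
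\begin{equation}\label{local}
\lambda(\cB_j\cap I')\ge\frac{c_2\lambda(I')}{\psi(j)}
\end{equation}
for all intervals $I'\subseteq I$ with $\lambda(I')\ge2^{-cT/4}$. The error term $O(2^{-cT/2})$ has been absorbed by using $\psi(j)\ll j^2$.

If $a_{s,t}\Lambda_x$ meets $\Omega^+$, then some $h$ with $0<|h_1|,|h_2|\le2^T$ satisfies $r(h)\norm{h\cdot\gamma(x)}\le1/(2y)$. Moving $x$ by at most $2^{-4T}$ changes the left-hand side by $O(2^{-T})$. So at every point of $\cB_j$ we have $Y_h\ge y$ for some $0<|h|\le2^T$.

Choose $b\in\NN$ with $2^b\ge16/c$, and a residue class modulo $b$ on which $\sum_{j\in\cJ}1/\psi(j)$ diverges. Let $j_1<j_2<\dots$ be the elements of $\cJ$ in this class, starting from any large one. Up to endpoints, the set $I\setminus(\cB_{j_1}\cup\dots\cup\cB_{j_{n-1}})$ is a disjoint union of dyadic intervals, each long enough for \eqref{local} to apply with $j=j_n$. Therefore
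\[
\lambda\Big(I\setminus\bigcup_n\cB_{j_n}\Big)\le\lambda(I)\prod_n\Big(1-\frac{c_2}{\psi(j_n)}\Big)=0.
\]
Since $j_1$ may be taken arbitrarily large, almost every $x$ lies in infinitely many $\cB_j$. This proves \textbf{(D)}, and with it Theorem \ref{curves}.\qed

\section{Proof of Theorem \ref{manifolds}: Non-degenerate manifolds}

Up to a null set, $\cM$ is covered by countably many pieces $\gamma(B_0)$ as in Theorem \ref{BKM}. Take $\psi(j)=\min\{\varphi(j/2),j^2\}$ and apply Lemma \ref{first} with $\cA_j=\cZ_j$. Almost every point is log-bad and satisfies $S_j\ll jT^d\psi(j)$. Proposition \ref{main} gives
\[
\Delta(\gamma;N)\ll J2^{dJ}\psi(J)\ll\Phi(N)\log\log N.\eqno\qed
\]

\section{Proof of Theorem \ref{fibres}: Fibres of dimension at least two}

Suppose first that \eqref{criterion} fails. Choose $N_k$ such that the numbers $z_k=\log\log N_k$ increase to infinity and $\Delta(\alpha;N_k)\ge k^3z_k(\log N_k)^d$. Put $z_0=0$ and $\varphi(z)=k^2z_k$ for $z_{k-1}<z\le z_k$. Then $\sum1/\varphi(j)\le\sum k^{-2}<\infty$. However, for every $\beta$,
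\[
\Delta((\alpha,\beta);N_k)\ge\Delta(\alpha;N_k)\ge k\,\Phi(N_k).
\]
So the fibre is not of Beck type.

From now on assume \eqref{criterion}. Then $\alpha$ is log-bad by Lemma \ref{lower}. Moreover, $\Delta(\alpha;N)\ll\Phi(N)$ whenever $\sum1/\varphi(j)$ converges, because then $\varphi(z)\gg z$. By Lemma \ref{reduction} it remains to verify \textbf{(C)} and \textbf{(D)} for $\beta\in[0,1)^m$.

If $h''$ and $g''$ are not proportional, then $(h\cdot\gamma,g\cdot\gamma)$ is uniformly distributed on $(\RR/\ZZ)^2$, and so $Y_h$ and $Y_g$ are independent. The next lemma deals with the case $h''=g''$.

\begin{lemma}\label{overlap}
There is a constant $C_1$ such that, for every $h''\ne0$,
\[
\sum_{\substack{h'\ne g'\\|h'|,|g'|\le2^T}}\lambda\big\{Y_{(h',h'')}\ge T^{-\kappa},\ Y_{(g',h'')}\ge T^{-\kappa}\big\}\ll\frac{T^{C_1}}{r(h'')^2}.
\]
\end{lemma}

\begin{proof}
Split the sum into $O(T^{2\ell})$ dyadic ranges $\max\{1,|h'_i|\}\asymp H_i$, $\max\{1,|g'_i|\}\asymp G_i$. Fix one of them and put
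\[
\delta_1=\frac{T^\kappa}{r(h'')\prod H_i},\qquad\delta_2=\frac{T^\kappa}{r(h'')\prod G_i}.
\]
Each set in the sum has measure $O(\min\{\delta_1,\delta_2\})$. It is empty unless $p=h'-g'$ satisfies $\norm{p\cdot\alpha}\ll\max\{\delta_1,\delta_2\}$.

The vector $p$ lies in a box $|p_i|\ll\max\{H_i,G_i\}$. As $\alpha$ is log-bad, the values $p\cdot\alpha$ on this box, including the value at $p=0$, are $\gg T^{-d-1}\prod\max\{H_i,G_i\}^{-1}$ apart modulo one. So the number of relevant non-zero $p$ is
\[
\ll T^{d+1}\max\{\delta_1,\delta_2\}\prod\max\{H_i,G_i\}.
\]
Each arises from $O(\prod\min\{H_i,G_i\})$ pairs $(h',g')$. The range therefore contributes $\ll T^{d+1}\delta_1\delta_2\prod H_iG_i=T^{d+1+2\kappa}r(h'')^{-2}$.
\end{proof}

\subsection{The convergence case}

Put $A=T^d\psi(j)$. Almost every $\gamma$ is log-bad by Lemma \ref{first}(a). The $h\in\cZ_j$ for which some coordinate of $h''$ has modulus at most $2^{T/j}$ have weight $O(T^d/j)$. By Lemma \ref{first}(b) they almost surely contribute $O(A)$ to $S_j$.

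Since $Y_{-h}=Y_h$, we may restrict the remaining $h$ to those for which the first coordinate of $h''$ is positive. Let $\cA_n$ consist of those for which the coordinates of $h''$ have greatest common divisor $n$. Then $W(\cA_n)\ll T^dn^{-m}$. By \eqref{max}, outside a set of measure $\ll\sum_nn^{1/2-m}/\psi(j)\ll1/\psi(j)$, we have $Y_h\le An^{-1/2}$ for all $n$ and all $h\in\cA_n$. So it suffices to bound $\sum_nR_n$, where
\[
R_n=\sum_{h\in\cA_n}Y_h\,\one\{T^{-\kappa}\le Y_h\le An^{-1/2}\}.
\]
By \eqref{mean}, $\sum_nR_n$ has mean $O(jT^d)=O(A)$.

Two terms of $R_n$ are independent unless they have the same $h''$. The term indexed by $h$ has second moment $O(An^{-1/2}/r(h))$. The vectors $h''$ occurring in $\cA_n$ satisfy
\[
\sum r(h'')^{-2}\le2^{-T/(2j)}\sum r(h'')^{-3/2}\ll2^{-T/(2j)}n^{-3m/2}.
\]
Hence Lemma \ref{overlap} gives, for large $j$ and all $n$,
\[
\operatorname{Var}R_n\ll T^dAn^{-m-1/2}+A^2T^{C_1}2^{-T/(2j)}n^{-3m/2}\ll T^dAn^{-5/2}.
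\]
By the triangle inequality, $\sum_nR_n$ has standard deviation $O((T^dA)^{1/2})$. It therefore exceeds its mean by $A$ only on a set of measure $O(1/\psi(j))$. Now \textbf{(C)} follows from the Borel--Cantelli lemma.

\subsection{The divergence case}

Let $\cJ$ and $\psi$ be as in \textbf{(D)}. For large $j\in\cJ$, let $\cH_j$ be the set of $h$ such that $h'\in[1,2^{T/2}]^\ell$ and $h''$ is a primitive vector in $(2^{T/2},2^T]^m$. For $h\in\cH_j$ put $E_h=\{\beta:Y_h\ge T^d\psi(j)\}$.

Since $m\ge2$, a positive proportion of the integer points in any dyadic box with large sides are primitive. Thus $W(\cH_j)\gg T^d$, and
\[
\sum_{h\in\cH_j}\lambda(E_h)=\frac{2W(\cH_j)}{T^d\psi(j)}\gg\frac1{\psi(j)}.
\]
The sum of these quantities over $j\in\cJ$ diverges.

If $h''\ne g''$, then these two vectors are not proportional, so $E_h$ and $E_g$ are independent. If $h''=g''$, then $h$ and $g$ lie in the same $\cH_j$. By Lemma \ref{overlap}, the total measure of the intersections $E_h\cap E_g$ over such pairs with $h\ne g$ is $\ll\sum_jT^{C_1}2^{-T/2}<\infty$.

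Consequently, the number of events $E_h$ that occur with $h\in\bigcup_{j\le J}\cH_j$ has variance at most its mean plus $O(1)$. The mean tends to infinity with $J$. By Chebyshev's inequality, almost every $\beta$ lies in infinitely many $E_h$. This proves \textbf{(D)} and completes the proof of Theorem \ref{fibres}.\qed

\section{Future development}

For general non-degenerate manifolds in dimension $d\ge3$ we have proved only the upper bound of Theorem \ref{manifolds}. We expect the factor $\log\log N$ there to be unnecessary.

\begin{conjecture}
Every non-degenerate submanifold of $\RR^d$ is of Beck type.
\end{conjecture}

Proposition \ref{main} and Lemma \ref{first} are available in all dimensions. What is missing is control of the correlations between different $Y_h$, which in the plane came from Theorem \ref{DJ}. We have also left open the case $m=1$ of Theorem \ref{fibres}. There all the vectors $h''$ are proportional, so the independence that we used is lost.

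\begin{thebibliography}{99}
\bibitem{Beck} J. Beck, \emph{Probabilistic Diophantine approximation, I. Kronecker sequences}, Ann. of Math. 140 (1994).
\bibitem{BDV} V. Beresnevich, D. Dickinson and S. Velani, \emph{Diophantine approximation on planar curves and the distribution of rational points}, Ann. of Math. 166 (2007).
\bibitem{BHV} V. Beresnevich, A. Haynes and S. Velani, \emph{Sums of reciprocals of fractional parts and multiplicative Diophantine approximation}, Mem. Amer. Math. Soc. 263 (2020).
\bibitem{BKM} V. Bernik, D. Kleinbock and G. A. Margulis, \emph{Khintchine-type theorems on manifolds: the convergence case for standard and multiplicative versions}, Int. Math. Res. Not. (2001).
\bibitem{Chow} S. Chow, \emph{Bohr sets and multiplicative Diophantine approximation}, Duke Math. J. 167 (2018).
\bibitem{CT} S. Chow and N. Technau, \emph{Smooth discrepancy and Littlewood's conjecture}, arXiv:2409.17006.
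\bibitem{CY} S. Chow and L. Yang, \emph{Effective equidistribution for multiplicative Diophantine approximation on lines}, Invent. Math. 235 (2024).
\bibitem{DJ} S. Datta and S. Jana, \emph{Multiplicative Diophantine approximation on nondegenerate planar curves}, arXiv:2612.20652.
\bibitem{DF} D. Dolgopyat and B. Fayad, \emph{Deviations of ergodic sums for toral translations II. Boxes}, Publ. Math. IH\'ES 132 (2020).
\bibitem{Kh} A. Khintchine, \emph{Ein Satz \"uber Kettenbr\"uche, mit arithmetischen Anwendungen}, Math. Z. 18 (1923).
\bibitem{KM} D. Kleinbock and G. A. Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. 148 (1998).
\bibitem{KN} L. Kuipers and H. Niederreiter, \emph{Uniform Distribution of Sequences}, Wiley, 1974.
\bibitem{Rog} C. A. Rogers, \emph{Mean values over the space of lattices}, Acta Math. 94 (1955).
\bibitem{Sch} W. M. Schmidt, \emph{Metrical theorems on fractional parts of sequences}, Trans. Amer. Math. Soc. 110 (1964).
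\bibitem{Sie} C. L. Siegel, \emph{A mean value theorem in geometry of numbers}, Ann. of Math. 46 (1945).
\bibitem{Skr} M. M. Skriganov, \emph{Ergodic theory on $SL(n)$, Diophantine approximations and anomalies in the lattice point problem}, Invent. Math. 132 (1998).
\bibitem{VV} R. C. Vaughan and S. Velani, \emph{Diophantine approximation on planar curves: the convergence theory}, Invent. Math. 166 (2006).
\bibitem{Yang} L. Yang, \emph{Effective version of Ratner's equidistribution theorem for $\mathrm{SL}(3,\mathbb R)$}, Ann. of Math. 202 (2025).
\end{thebibliography}

\end{document}
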